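\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{remark}[lemma]{Remark}
\DeclareMathOperator{\Ack}{Ack}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\mix}{mix}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\e}{\epsilon}
\newcommand{\ang}[1]{\langle #1\rangle}

\title{The Order of the Ackermann Bound for Hypergraph Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

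\begin{document}
\maketitle

\begin{abstract}
Moshkovitz and Shapira showed that a regular partition of a $k$-uniform hypergraph may need a number of clusters given by the $k$-th Ackermann function $\Ack_k$. The argument of $\Ack_k$ in their bound is logarithmic in the error, whereas in the known upper bounds it is polynomial.

We determine this argument up to a constant factor for every $k\ge2$. At edge density $p$ it is $\Theta(\delta^{-1}\log(1/p))$ for $\ang\delta$-regular partitions, and $\Theta(\e^{-2}\log(1/p))$ for R\"odl--Schacht partitions whose total irregularity is an $\e$-fraction of the number of edges. We also prove the hypergraph removal lemma with the bound $\Ack_k(O(\log(1/\e)))$, as Moshkovitz and Shapira anticipated.
\end{abstract}

\section{Introduction}

Szemer\'edi's regularity lemma~\cite{Sz} splits the vertices of any graph into boundedly many clusters, most pairs of which look random. Its extension to $k$-uniform hypergraphs, or \emph{$k$-graphs}, yields the hypergraph removal lemma and with it Szemer\'edi's theorem. The extension is due to Frankl and R\"odl~\cite{FR} for $k=3$, and to Gowers~\cite{G07} and Nagle, R\"odl, Schacht and Skokan~\cite{NRS,RSk} in general. Tao~\cite{Tao} and R\"odl and Schacht~\cite{RS} gave further versions. To describe the bounds, put $\Ack_1(x)=2^x$ and let $\Ack_{k+1}(x)$ be the result of applying $\Ack_k$ to the number $1$ a total of $\lfloor x\rfloor$ times. With error $\e$, and polynomial precision for the lower levels of the partition, the number of clusters is at most $\Ack_k$ of a polynomial in $1/\e$.

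For graphs the size of the bound is well understood. Gowers~\cite{G97} proved that a tower of polynomial height is necessary. Fox and Lov\'asz~\cite{FL} showed that the height is $\Theta(\e^{-2})$ when $\e$ measures the total irregularity of the partition. If a fixed fraction of the edges of a graph of density $p$ may be modified, the height is $\Theta(\log(1/p))$~\cite{SRAL}.

For $k\ge3$, Moshkovitz and Shapira~\cite{MS} introduced a very weak notion called $\ang\delta$-regularity. For a fixed small $\delta$ they proved a lower bound of $\Ack_k(\log(1/p)-k)$ at density $p$, and they suggested that a matching upper bound should hold. Their reduction to the lemma of R\"odl and Schacht needs $\e=O(p)$, so for that lemma it gives $\Ack_k(\Omega(\log(1/\e)))$. For $k=3$, Terry~\cite{Terry} obtained $\Ack_3(\Omega(\e^{-1/7}))$, but with the precision of the pair partition itself of wowzer type. Our main result gives the order of the argument of $\Ack_k$ in both the error and the density.

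\begin{theo}[Main result, informal statement]\label{thm:informal}
Let $k\ge2$. The number of clusters needed for $k$-graphs of density at least $p$ is
\begin{itemize}
\item $\Ack_k(\Theta(\delta^{-1}\log(1/p)))$ for a $\ang\delta$-regular partition;
\item $\Ack_k(\Theta(\e^{-2}\log(1/p)))$ for an equitable partition whose irregularity is at most $\e$ times the number of edges.
\end{itemize}
\end{theo}

The formal statements are Theorems~\ref{thm:delta} and~\ref{thm:irr}. The second one contains the theorem of Fox and Lov\'asz, for bipartite graphs, as the case $k=2$, $p=1/2$. It also replaces the logarithm of~\cite{MS} by a polynomial.

\begin{coro}\label{cor:RS}
For every $k\ge2$ and small $\e>0$ there are arbitrarily large $k$-partite $k$-graphs of density $1/2$ with the following property. Every R\"odl--Schacht partition that refines the vertex classes, is $\e$-regular, and is $f$-equitable with $f(x)\le(\e x)^{2^k}$, has at least $\Ack_k(\Omega_k(\e^{-2}))$ clusters.
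\end{coro}

We do not determine the exact power of $1/\e$ for the definition of $\e$-regularity used in Corollary~\ref{cor:RS}. The same caveat applies to~\cite{FL} and Szemer\'edi's original definition.

Our upper bound argument also confirms a second suggestion from~\cite{MS}. For $k=2$ the following theorem is due to Fox~\cite{Fox}. For $k\ge3$ the best earlier bounds we know of have a power of $1/\e$ in place of the logarithm.

\begin{theo}[Removal lemma]\label{thm:removal}
For every $k$-graph $F$ on $\ell$ vertices there is $C$ such that the following holds for $0<\e\le1/2$ and $n\ge n_0(F,\e)$. An $n$-vertex $k$-graph with fewer than $n^\ell/\Ack_k(C\log(1/\e))$ copies of $F$ can be made $F$-free by deleting at most $\e n^k$ edges.
\end{theo}

\subsection{Paper overview}

Section~\ref{sec:def} contains the definitions, the formal statements and an outline of the construction. We prove the lower bound for $\ang\delta$-regularity in Section~\ref{sec:LB} and the one for irregularity in Section~\ref{sec:RS}. Both upper bounds are proved in Section~\ref{sec:UB}, and the removal lemma in Section~\ref{sec:removal}. The only outside results we use are Hoeffding's inequality and standard facts about entropy.

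\paragraph{How is this paper related to earlier work?}
Forcing a partition to refine finer and finer partitions by means of codes is Gowers's idea~\cite{G97}. From~\cite{MS} we take the view of a $k$-graph as a bipartite graph between $(k-1)$-tuples and vertices, and the idea of forcing a partition of the $(k-1)$-tuples that is hard one level down. We do not use the core graph construction of~\cite{MS}. It is replaced by the masked gadgets of Subsection~\ref{sub:gadgets}.

The upper bounds combine known methods: entropy increments~\cite{Tao2,Fox}, weak regularity~\cite{FK}, regular approximation by iterating weak regularity and perturbing~\cite{CF,SRAL}, and the use of regular approximation in the induction on $k$~\cite{RS,SRAL}.

\section{Regularity Notions and Proof Overview}\label{sec:def}

\subsection{Preliminary definitions}

Let $V_1,\dots,V_\ell$ be disjoint sets of size $n$. We have $\ell=k$ except in Section~\ref{sec:removal} and the lemmas it uses. For $I\subseteq[\ell]$ put $V_I=\prod_{i\in I}V_i$, and write $x_I$ for the restriction of a tuple $x$ to $I$. A $k$-partite $k$-graph is a set $H\subseteq V_{[k]}$. Its density on a set $R$ of tuples is $d_H(R)=|H\cap R|/|R|$. All random points are uniform, $\log$ is to base $2$, and $x\pm y$ denotes a number in $[x-y,x+y]$.

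\begin{definition}[$j$-partition]
A \emph{$j$-partition} $\cP$ consists of a partition $\cP_I$ of $V_I$ for each $1\le|I|\le j$, such that the part containing $x\in V_I$ determines the part containing $x_J$ for each nonempty $J\subset I$. The parts of the $\cP_{\{i\}}$ are the \emph{clusters}, and their number is the \emph{order} of $\cP$.

For $2\le|I|\le j+1$, two tuples of $V_I$ lie in the same \emph{polyad} if their restrictions to each nonempty $J\subsetneq I$ lie in the same part. We write $\partial_I\cP$ for the partition of $V_I$ into polyads.
\end{definition}

The \emph{box} of a part or polyad is the product of clusters containing it. If $K\subseteq V_I$ is a part or polyad and $i\in I$, $|I|\ge2$, then $K\subseteq A\times B$ for some $A\in\cP_{I\setminus\{i\}}$ and $B\in\cP_{\{i\}}$. Thus $K$ is a bipartite graph on $(A,B)$, which we call an \emph{auxiliary graph} of $K$.

A \emph{cylinder} in $V_I$ is a set of the form $\{x: x_{I\setminus\{i\}}\in S_i\text{ for all }i\in I\}$. Polyads are cylinders, and so are intersections of cylinders. A partition of a $k$-graph always means a $(k-1)$-partition.

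\subsection{Two notions of regularity}

\begin{definition}[$\ang\delta$-regularity~\cite{MS}]
A bipartite graph $G$ on $(A,B)$ is \emph{$\ang\delta$-regular} if $d_G(A'\times B')\ge\frac12d_G(A\times B)$ whenever $A'\subseteq A$, $B'\subseteq B$, $|A'|\ge\delta|A|$ and $|B'|\ge\delta|B|$. A partition $\cP$ is \emph{$\ang\delta$-good} if all auxiliary graphs of its parts are $\ang\delta$-regular.

A $\ang\delta$-good $\cP$ is a \emph{$\ang\delta$-regular partition of $H$} if, for each $i\in[k]$, adding or removing at most $\delta|H|$ edges makes $H$ a $\ang\delta$-regular bipartite graph on every pair $(A,B)\in\cP_{[k]\setminus\{i\}}\times\cP_{\{i\}}$.
\end{definition}

\begin{definition}[Equitable partition]\label{def:eq}
A $j$-partition is \emph{$\rho$-equitable}, with parameters $a_1,\dots,a_j$, if the following hold. Each $V_i$ is split into $a_1$ clusters whose sizes differ by at most one. For $2\le|I|\le j$, each polyad $P\subseteq V_I$ is split into $a_{|I|}$ (possibly empty) parts $F$, each satisfying
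\[|F\cap S|=|P\cap S|/a_{|I|}\pm\rho|Q|\]
for all cylinders $S$, where $Q$ is the box of $P$. We write $a=\max\{1,a_2,\dots,a_j\}$.
\end{definition}

This is the equitability of R\"odl and Schacht up to a polynomial change in the precision; see Subsection~\ref{sub:cor}. Following~\cite{FL}, we define the \emph{irregularity} of a partition $\cP$ of $H$ by
\[\irr(H,\cP)=\sum_{P\in\partial_{[k]}\cP}\ \max_{S\text{ a cylinder}}\big|\,|H\cap P\cap S|-d_H(P)|P\cap S|\,\big|.\]

\begin{remark}
The partitions of~\cite{MS} also refine the vertex classes, but they cover in addition the tuples with two vertices in one class. Discarding these tuples shows that our lower bounds apply to them. Conversely, an equitable partition can be extended by leaving every polyad of such tuples undivided. The proof of Lemma~\ref{lem:count} applies to the extension with $1$ in place of $a_{|J|}$ for these tuples, so our upper bound for $\ang\delta$-regularity applies as well.
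\end{remark}

\subsection{Formal statement of the main result}

Let $M_k(\delta,p)$ be the least $M$ such that, for all large $n$, every $k$-partite $k$-graph of density at least $p$ has a $\ang\delta$-regular partition of order at most $M$.

\begin{theo}\label{thm:delta}
For every $k\ge2$ there is $C$ such that for $0<\delta\le2^{-20k}$ and $0<p\le1/16$,
\[\Ack_k\big(2^{-16k}\delta^{-1}\log(1/p)\big)\le M_k(\delta,p)\le\Ack_k\big(C\delta^{-1}\log(1/p)\big).\]
\end{theo}

The main theorem of~\cite{MS} concerns $\delta=2^{-16^k}$, and assumes that the partition refines a prescribed initial partition. Theorem~\ref{thm:delta} needs no such assumption.

Let $N_{k,D}(\e,p)$ be the least $N$ such that, for all large $n$, every $k$-partite $k$-graph $H$ of density at least $p$ has an $(\e/a)^D$-equitable partition $\cP$ of order at most $N$ with $\irr(H,\cP)\le\e|H|$.

\begin{theo}\label{thm:irr}
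For every $k\ge2$ and $D\ge2^k$ there are $c,C,\e_0>0$ such that for $0<\e\le\e_0$ and $0<p\le1/2$,
\[\Ack_k\big(c\e^{-2}\log(1/p)\big)\le N_{k,D}(\e,p)\le\Ack_k\big(C\e^{-2}\log(1/p)\big).\]
\end{theo}

\subsection{The core construction and proof overview}

Each vertex carries a long binary string. We show that a regular partition must essentially determine longer and longer prefixes of these strings. A \emph{gadget} is a function on $V_{[k-1]}\times V_k$ that encodes a label of one side, and reveals the symbol of the codeword indexed by a label of the other side. A regular partition that determines the index must determine the encoded label. Two gadgets, together with an induction on $k$, turn a prefix of length $d$ into one of length $\Ack_{k-1}(d)$. The task is to fit as many gadgets as possible into one $k$-graph.

\paragraph{Why do the gadgets not interfere?}
Each gadget is shifted by private coordinates, its \emph{masks}, on both sides. Changing one mask of a vertex changes one gadget and no other, so each gadget can be tested in isolation. We can then take the majority of $\Theta(\e^{-2})$ gadgets, since each of them decides the vote with probability of order $\e$.

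\paragraph{Why do the errors not accumulate?}
The codes have large distance, and the masks make every function of the gadgets a good expander. As a result, a gadget tolerates an error of $0.01$ in the index and returns a much smaller error in the encoded label, however many gadgets came before it.

\section{The Lower Bound in Theorem~\ref{thm:delta}}\label{sec:LB}

\paragraph{Set-up.}
A \emph{label} on a finite set $Z$ is any function $L$ on $Z$. A partition $\cQ$ of $Z$ \emph{determines $L$ up to $\beta$} if some function constant on its parts, called a \emph{predictor}, differs from $L$ on at most $\beta|Z|$ points. It then determines every function of $L$ up to $\beta$ as well. Put
\[\mix(L,\cQ)=\Pr[L(z)\ne L(z')],\]
where $z\in Z$ is random and $z'$ is random in the part of $z$. Predicting the most common value on each part shows that $\cQ$ determines $L$ up to $\mix(L,\cQ)$.

\begin{lemma}[Codes]\label{lem:code}
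Let $m\in\{1,2\}$, $d\ge30$ and $N\le2^{d/2}$. There is $\phi\colon\{0,1\}^N\times\F_2^d\to\F_2^m$ such that for all $L\ne L'$ and all affine maps $\lambda\colon\F_2^d\to\F_2^m$,
\[\Pr_w[\phi(L,w)+\phi(L',w)=\lambda(w)]\le2^{-m}+0.01.\]
\end{lemma}
\begin{proof}
Choose $\phi$ at random. By Hoeffding's inequality a given triple $(L,L',\lambda)$ fails with probability at most $\exp(-2^d/5000)\le\exp(-6\cdot2^{d/2})$. There are at most $2^{3\cdot2^{d/2}}$ triples.
\end{proof}

We write $\phi$ for such a code, with parameters given by its arguments. Each $V_i$ will be a product of finitely many coordinate spaces. One coordinate is a binary string $w_i$, long enough for all our uses, and $w_{i,d}\in\F_2^d$ denotes its first $d$ bits. Unused coordinates make the classes equal in size and as large as we like. Put
\[\beta_j=2^{-4j-3},\qquad\beta=2^{-4k},\]
so that $\beta\le\beta_{k-1}\le\beta_1<0.01$.

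\subsection{Key inductive proof}

\begin{lemma}\label{lem:down}
Let $\cA,\cB$ be partitions of sets $X,Y$. Let $\mathcal C$ be a partition of $X\times Y$ in which each part is an $\ang\alpha$-regular graph on some $(A,B)\in\cA\times\cB$. Let $g(x,y)=\psi(L(x),w(y))$, where $L,w$ are labels and
\[\Pr_y[g(x,y)\ne g(x',y)]\ge0.49\quad\text{whenever }L(x)\ne L(x').\]
If $\mathcal C$ determines $g$ up to $\alpha$ and $\cB$ determines $w$ up to $0.01$, then $\cA$ determines $L$ up to $16\alpha$.
\end{lemma}
\begin{proof}
Let $\hat g,\hat w$ be the predictors and let $G=\{y:\hat w(y)=w(y)\}$. Fix $A,B$, let $w_B$ be the value of $\hat w$ on $B$, and put $B'=B\cap G$. For a part $F\subseteq A\times B$, let $A_F$ be the set of $x\in A$ for which $\psi(L(x),w_B)$ differs from the value of $\hat g$ on $F$. Let $\err(F)$ count the points of $F$ where $\hat g\ne g$. These include all of $F\cap(A_F\times B')$, so
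\[\frac{|F|}{|A||B|}|A_F||B'|\le2\err(F)+\alpha|F|.\]
Indeed, this follows from regularity if $|A_F|\ge\alpha|A|$ and $|B'|\ge\alpha|B|$, and is trivial otherwise.

For each such $F$, two independent points of $A$ give different values of $\psi(L(\cdot),w_B)$ with probability at most $2|A_F|/|A|$. Average this over $F$ with weights $|F|/(|A||B|)$, and sum over $A,B$. For random $x,y$, and $x'$ random in the part of $x$, we get
\[\Pr[y\in G,\ g(x,y)\ne g(x',y)]\le\frac2{|X||Y|}\sum_F(2\err(F)+\alpha|F|)\le6\alpha.\]
The left side is at least $(0.49-0.01)\mix(L,\cA)$.
\end{proof}

The next lemma provides a short label on $j$-tuples that no good partition can determine without having very many clusters.

\begin{lemma}[Induction on the uniformity]\label{lem:ind}
For $1\le j\le k-1$ and $d\ge30$ there is a label $L_{j,d}$ on $V_{[j]}$, consisting of at most $2^d$ bits and depending only on $w_1,\dots,w_j$, with the following property. If $\cP$ is $\ang{\beta_{k-1}}$-good and $\cP_{[j]}$ determines $L_{j,d}$ up to $\beta_j$, then $\cP_{\{1\}}$ determines $w_{1,\Ack_j(d)}$ up to $\beta_1$.
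\end{lemma}
\begin{proof}
For $j=1$ take $L_{1,d}=w_{1,2^d}$. For $j\ge2$ put $e_0=d$ and $e_{r+1}=\Ack_{j-1}(e_r)$. Using codes with $m=1$, let $L_{j,d}$ consist of $w_{1,d}$ and the bits
\begin{equation}\label{eq:bits}
\phi(w_{j,2e_r},\,w_{1,e_r}),\qquad\phi(L_{j-1,e_r},\,w_{j,2e_r})\qquad(0\le r<d).
\end{equation}
It has $3d\le2^d$ bits. We show by induction on $r\le d$ that $\cP_{\{1\}}$ determines $w_{1,e_r}$ up to $\beta_1$. This suffices, as $e_d\ge\Ack_j(d)$.

For $r=0$, apply Lemma~\ref{lem:down} with $w$ constant and $\psi(L,w)=L$. It shows that if $\cP_{[i]}$ determines $w_{1,d}$ up to $\beta_i$, then $\cP_{[i-1]}$ does so up to $16\beta_i=\beta_{i-1}$. Use this for $i=j,\dots,2$.

Suppose the assertion holds for some $r<d$. Then $\cP_{[j-1]}$ also determines $w_{1,e_r}$ up to $\beta_1$. Apply Lemma~\ref{lem:down} to the first bit in~\eqref{eq:bits}, with $X=V_j$, $Y=V_{[j-1]}$ and $\mathcal C=\cP_{[j]}$. It follows that $\cP_{\{j\}}$ determines $w_{j,2e_r}$ up to $\beta_{j-1}$. Now apply it to the second bit, with the sides exchanged. It follows that $\cP_{[j-1]}$ determines $L_{j-1,e_r}$ up to $\beta_{j-1}$. The case $j-1$ of the lemma gives the assertion for $r+1$.
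\end{proof}

\subsection{Masked gadgets}\label{sub:gadgets}

From now on $X=V_{[k-1]}$ and $Y=V_k$. Given $\cP$, we put $\cA=\cP_{[k-1]}$ and $\cB=\cP_{\{k\}}$. Fix $m\in\{1,2\}$ and $d_0\ge30$, and let
\[T=2^{d_0},\qquad d_{r+1}=\Ack_{k-1}(d_r).\]
A gadget has an \emph{input side} $U$ with a label $w\in\F_2^d$, and a \emph{target side} $Z$ with a label $L$. For $r=0,1,\dots$, \emph{round} $r$ consists of the following two gadgets, in this order:
\[
\begin{array}{llll}
U=X,& w=w_{1,d_r},& Z=Y,& L=w_{k,2d_r};\\
U=Y,& w=w_{k,2d_r},& Z=X,& L=L_{k-1,d_r}.
\end{array}
\]
Each gadget that we use receives three new coordinates of its own. They are a mask $\sigma\in\F_2^m$ on the input side, and a mask $\sigma'\in\F_2^m$ and a linear map $\Lambda\colon\F_2^d\to\F_2^m$ on the target side. Coordinates on the side $X$ are placed in $V_1$. The \emph{value} of the gadget at $z\in Z$, $u\in U$ is
\[g(z,u)=\phi(L(z),w(u))+\Lambda(z)w(u)+\sigma'(z)+\sigma(u).\]
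Let $\mathbf g(x,y)$ be the vector of values of any finite set of gadgets. The masks and Lemma~\ref{lem:code} give two properties.
\begin{enumerate}
\item[(G1)] If one of $x,y$ is fixed and the other is random, then $\mathbf g(x,y)$ is uniform and independent of the strings $w_i$ of the random point.
\item[(G2)] For fixed $z,z'$, the event $g(z,u)=g(z',u)$ depends only on $w(u)$. If $L(z)\ne L(z')$, its probability is at most $2^{-m}+0.01$.
\end{enumerate}

\begin{lemma}[Expansion]\label{lem:exp}
Let $\Pi=\Pi(\mathbf g)$ be a nonnegative function of $\mathbf g$ with mean $1$. For all real functions $f$ on $X$ and $h$ on $Y$,
\[\big|\E[(\Pi-1)f(x)h(y)]\big|\le T^{-1/2}\|f\|_2\|h\|_2,\]
where the norms are taken with respect to the uniform probability measures.
\end{lemma}
\begin{proof}
Expand $\Pi-1=\sum_{\xi\ne0}\widehat\Pi(\xi)\chi_\xi(\mathbf g)$ in characters, and note that $|\widehat\Pi(\xi)|\le1$. Write $x=(x^\circ,\mathbf s)$ and $y=(y^\circ,\mathbf s')$, where $\mathbf s,\mathbf s'$ list the masks of these gadgets on the two sides. Then $\mathbf g=\mathbf g^\circ(x^\circ,y^\circ)+\mathbf s+\mathbf s'$. Put $f_\xi(x^\circ)=\E_{\mathbf s}[f(x)\chi_\xi(\mathbf s)]$ and define $h_\xi$ likewise. We have
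\[\E[\chi_\xi(\mathbf g)fh]=\E[\chi_\xi(\mathbf g^\circ)f_\xi h_\xi],\qquad\sum_\xi\|f_\xi\|_2\|h_\xi\|_2\le\|f\|_2\|h\|_2,\]
the latter by Parseval and Cauchy--Schwarz. So it is enough to bound the first expression by $T^{-1/2}\|f_\xi\|_2\|h_\xi\|_2$ in absolute value, for $\xi\ne0$.

Choose a gadget on which $\xi$ has a component $\xi_0\ne0$. By symmetry assume that its target side is $X$. Fix all coordinates of $x^\circ$ except the map $\Lambda$ of this gadget. Then
\[\E_{y^\circ}[\chi_\xi(\mathbf g^\circ)h_\xi]=\E_{w\in\F_2^d}\big[\Psi(w)(-1)^{\ang{\Lambda^{\mathsf T}\xi_0,\,w}}\big]\]
for a function $\Psi$ that does not depend on $\Lambda$ and has $\|\Psi\|_2\le\|h_\xi\|_2$. Since $\Lambda^{\mathsf T}\xi_0$ is uniform in $\F_2^d$, the mean square of this expression over $\Lambda$ is $2^{-d}\|\Psi\|_2^2\le\|h_\xi\|_2^2/T$. Now apply Cauchy--Schwarz in $x^\circ$.
\end{proof}

\subsection{Putting everything together}

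Take $m=2$, let $T$ be the largest power of $2$ not exceeding $1/(64\delta)$, and put
\[b=\beta^2T/64,\qquad s=\lfloor\log(1/p)/4\rfloor.\]
The assumptions of Theorem~\ref{thm:delta} imply that $d_0\ge30$, that $b,s$ are positive integers, and that $bs\ge2^{-16k}\delta^{-1}\log(1/p)$.

A further coordinate of $V_k$ splits $Y$ into equal \emph{blocks} $Y_0,\dots,Y_{b-1}$. Assign the rounds $ts,\dots,(t+1)s-1$ to block $t$. A pair $(x,y)$ with $y\in Y_t$ is an edge of $H$ if all $2s$ gadgets of block $t$ vanish at $(x,y)$. By (G1), the density of $H$ is $p'=16^{-s}\ge p$.

Let $\cP$ be a $\ang\delta$-regular partition of $H$. We consider a gadget of block $t$ on $X\times Y_t$ only. Its sides $Z,U$ are thus $X$ and $Y_t$ in some order, partitioned by $\cA$ and by the restriction of $\cB$.

\begin{prop}[Core proposition]\label{prop:core}
Suppose that the gadget is the first one of round $0$, or that the partition of $U$ determines $w$ up to $0.01$. Then the partition of $Z$ determines $L$ up to $\beta$.
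\end{prop}
\begin{proof}
For $R\subseteq X\times Y$ define
\[\mu(R)=\frac{b\,|H\cap R|}{|H|},\qquad\nu(R)=\frac b{|H|}\sum_{A\in\cA,\,B\in\cB}d_H(A\times B)\,|R\cap(A\times B)|.\]
Both measures have total mass $b$. We begin with a lower and an upper estimate for $\nu$.

By Lemma~\ref{lem:exp}, the function $W=1_H/p'$ satisfies the inequality of that lemma on each $X\times Y_{t'}$. Averaging over $t'$ shows that it does so on $X\times Y$. For $Z'\subseteq Z$ and $U'\subseteq U$ we have $\nu(Z'\times U')=b\,\E[Wfh]$, where $f,h$ are the averages of the two indicator functions over the parts of $\cA$ and $\cB$. One of the two sets lies in $Y_t$, so $\|f\|_2\|h\|_2\le b^{-1/2}$. Hence
\begin{equation}\label{eq:low}
\nu(Z'\times U')\ge\frac{|Z'||U'|}{|Z||U|}-\sqrt{b/T}.
\end{equation}

Next remove from $U$ the points where the predictor of $w$ errs; for the very first gadget remove nothing. Split what remains of each part according to the value of $(w,\sigma)$. A part gives at most $4T$ pieces if $U=X$, and at most $4$ pieces if $U=Y_t$. Call a piece a \emph{class} if it contains at least a $\delta$-fraction of the whole part of $\cA$ or $\cB$ in which it lies. The other pieces cover at most a fraction $\max\{4T\delta,4b\delta\}\le1/16$ of $U$. So the union $G$ of the classes has $|G|\ge0.92|U|$.

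We claim that every set $R=\bigcup_CR_C\times C$, with $C$ ranging over the classes and $R_C\subseteq Z$, satisfies
\begin{equation}\label{eq:dom}
\nu(R)\le2\mu(R)+4b\delta.
\end{equation}
To see this, split $R$ into the rectangles $(R_C\cap E)\times C$, where $E$ ranges over the whole parts of $\cA$ or $\cB$ on the target side. Those with $|R_C\cap E|<\delta|E|$ cover at most a $\delta$-fraction of each $A\times B$, so their total $\nu$-mass is at most $b\delta$. Let $R'$ be the union of the others. Let $H'$ be the modification of $H$ that is $\ang\delta$-regular on all pairs $(A,B)$, and define $\mu',\nu'$ from $H'$, keeping the factor $b/|H|$. Then $\nu'(R')\le2\mu'(R')$. On any set, $\mu',\nu'$ differ from $\mu,\nu$ by at most $b\delta$. This proves~\eqref{eq:dom}.

The set $R_0=\{(z,u):u\in G,\ g(z,u)\ne0\}$ has the above form and contains no edge. Thus $\nu(R_0)\le4b\delta$.

In each part of $Z$ choose two independent random points. For $z\in Z$ denote the two points chosen in its part by $z_1,z_2$. Let $Z^*=\{z:L(z_1)\ne L(z_2)\}$ and $\zeta=|Z^*|/|Z|$, so that $\E\zeta$ is the quantity $\mix$ for $L$ and the partition of $Z$. The set $Z^*\times G$ is covered by
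\[R_i=\{(z,u):(z_i,u)\in R_0\}\quad(i=1,2),\qquad R_3=\{(z,u)\in Z^*\times G:g(z_1,u)=g(z_2,u)\}.\]
The $\nu$-weight of $(z,u)$ depends on $z$ only through its part, so $\E\nu(R_i)=\nu(R_0)$ for $i=1,2$. By (G1), $w(u)$ is uniform among the neighbours $u\in U$ of any $z$, and these form a $p'$-fraction of $U$. So (G2) gives $\mu(R_3)\le0.26\zeta$, and~\eqref{eq:dom} gives $\nu(R_3)\le0.52\zeta+4b\delta$. Comparing with~\eqref{eq:low} and taking expectations,
\[(0.92-0.52)\,\E\zeta\le\sqrt{b/T}+12b\delta\le\beta/4.\]
Hence $\E\zeta\le\beta$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:delta}]
Consider round $r<bs$, in block $t$. Suppose that $r=0$, or that $\cP_{\{1\}}$, and hence $\cA$, determines $w_{1,d_r}$ up to $\beta_1$. By Proposition~\ref{prop:core} for the first gadget of the round, $\cB$ determines $w_{k,2d_r}$ on $Y_t$ up to $\beta$. By the proposition for the second gadget, $\cA$ determines $L_{k-1,d_r}$ up to $\beta$. As $\delta\le\beta_{k-1}$, Lemma~\ref{lem:ind} shows that $\cP_{\{1\}}$ determines $w_{1,d_{r+1}}$ up to $\beta_1$.

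By induction, $\cP_{\{1\}}$ determines a uniform string of $d_{bs}$ bits up to $0.01$. It therefore has at least $0.99\cdot2^{d_{bs}}\ge d_{bs}\ge\Ack_k(bs)$ clusters.
\end{proof}

\section{Lower Bounds for the R\"odl--Schacht Regularity Lemma}\label{sec:RS}

\subsection{Counting in equitable partitions}

We need a form of the dense counting lemma of Kohayakawa, R\"odl and Skokan~\cite{KRS}, and include its short proof. Let $\cP$ be a $\rho$-equitable $j$-partition, let $E\subseteq[\ell]$ and let $x^*\in V_E$. Let $\mathcal J$ be a family of nonempty subsets of $E$ of size at most $j$ that contains all singletons and is closed under taking nonempty subsets.

Let $K$ be the set of $x\in V_E$ such that $x_J$ lies in the part of $x^*_J$ for all $J\in\mathcal J$. For $I\subseteq E$ define $K_I$ in the same way, using only the singletons and the members of $\mathcal J$ contained in $I$. Thus $K_\emptyset$ is a product of clusters.

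\begin{lemma}\label{lem:count}
Suppose $\rho\le2^{-\ell-2}\gamma a^{-2^\ell}$ with $\gamma\le1$. Then $|K|\ge\frac12a^{-2^\ell}|K_\emptyset|$. Moreover, for every set $S=S_I\times\prod_{i\in E\setminus I}S_i$, with $S_I\subseteq V_I$ and $S_i\subseteq V_i$,
\[\frac{|K\cap S|}{|K|}=\frac{|K_I\cap S|}{|K_I|}\pm\gamma.\]
\end{lemma}
\begin{proof}
Starting from $K\cap S$, drop the conditions for the sets $J\in\mathcal J$ with $|J|\ge2$ and $J\not\subseteq I$, one at a time and largest first. When $J$ is dropped, no other remaining condition involves all coordinates of $J$, and the conditions for its proper subsets are still present. So, once the coordinates outside $J$ are fixed, the other conditions define a cylinder inside the polyad of $x_J^*$. By Definition~\ref{def:eq}, the count with the condition for $J$ equals $1/a_{|J|}$ times the count without it, up to $\rho|K_\emptyset|$. Hence
\[|K\cap S|=\lambda|K_I\cap S|\pm2^\ell\rho|K_\emptyset|,\]
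where $\lambda\ge a^{-2^\ell}$ does not depend on $S$. The case $I=\emptyset$, $S=V_E$ gives the first assertion. Comparing a general $S$ with $S=V_E$ gives the second, with error at most $2^{\ell+1}\rho|K_\emptyset|/|K|\le\gamma$.
\end{proof}

Take $I=E\setminus\{i\}$ in the lemma. It shows that each auxiliary graph $K\subseteq A\times B$ of a part or polyad satisfies
\begin{equation}\label{eq:unif}
|K\cap(A'\times B')|=\Big(\frac{|A'||B'|}{|A||B|}\pm\gamma\Big)|K|\qquad(A'\subseteq A,\ B'\subseteq B).
\end{equation}
In particular, $\cP$ is $\ang{\sqrt{2\gamma}}$-good.

\subsection{The lower bound}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:irr}]
Use gadgets with $m=1$ and $d_0=8k+14$, so that $T^{-1/2}\le\beta/8$. Let $q$ be the largest odd integer with $16T\e\sqrt q\le\beta/8$, and let $s=\lfloor\log(1/p)\rfloor$. Divide the first $sq$ gadgets into $s$ groups of size $q$. A pair $(x,y)$ is an edge of $H$ if, in every group, most gadgets have the value $1$ at $(x,y)$. The density of $H$ is $p'=2^{-s}\ge p$.

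Let $\cP$ be $(\e/a)^D$-equitable with $\irr(H,\cP)\le\e|H|$. For small $\e_0$, Lemma~\ref{lem:count} applies with $\gamma=\e$, and $\cP$ is $\ang{\beta_{k-1}}$-good. Each $A\times B$, with $A\in\cA$ and $B\in\cB$, is a union of polyads, and each rectangle in it is a cylinder. Applying~\eqref{eq:unif} to these polyads gives
\begin{equation}\label{eq:cut}
\sum_{A,B}\ \max_{A'\subseteq A,\,B'\subseteq B}\big|\,|H\cap(A'\times B')|-d_H(A\times B)|A'||B'|\,\big|\le\irr(H,\cP)+\e|H|\le2\e|H|.
\end{equation}

We show that the statement of Proposition~\ref{prop:core} holds for each of our gadgets, now on all of $X\times Y$. For $u\in U$ let $\bar u$ be obtained by flipping the mask $\sigma(u)$ of this gadget. Let $G$ be the set of $u$ such that the predictor of $w$ is correct at both $u$ and $\bar u$; for the very first gadget let $G=U$. Then $|G|\ge0.98|U|$, and $w$ takes at most $T$ values on the intersection of $G$ with any part. Define
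\[\Theta(z,u)=1_G(u)\Big((-1)^{g(z,u)}-\E_{z'}(-1)^{g(z',u)}\Big),\]
where $z'$ is random in the part of $z$.

On each pair of parts, $\Theta$ is a sum of at most $T$ products $f(z)h(u)$, one for each value of $w$. Here $|f|\le2$, $|h|\le1$, and $f$ has mean zero on its part. Subtract $d_H(A\times B)$ from $1_H$ and split $f,h$ into positive and negative parts. Then~\eqref{eq:cut} gives
\begin{equation}\label{eq:test}
|\E[1_H\Theta]|\le16T\e p'.
\end{equation}

Call $(z,u)$ \emph{pivotal} if the other $q-1$ gadgets of the group are tied and all other groups have majority $1$. By (G1), this event has probability
\[\iota=2p'\binom{q-1}{(q-1)/2}2^{-(q-1)}\ge p'/\sqrt q.\]
Flipping $\sigma(u)$ changes our gadget and no other. So $\Theta(z,\bar u)=-\Theta(z,u)$. Also, $1_H(z,u)-1_H(z,\bar u)$ equals $-(-1)^{g(z,u)}$ on pivotal pairs and $0$ elsewhere. Pairing $u$ with $\bar u$ therefore gives the identity
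\[-\E[1_H\Theta]=\Pr\big[(z,u)\text{ is pivotal},\ u\in G,\ g(z,u)\ne g(z',u)\big].\]

Put $f(z)=\Pr_{z'}[L(z')\ne L(z)]$ and $\zeta=\E f$. Let $\Pi$ be the indicator of the pivotal event divided by $\iota$. By (G1), given $z$, that event has probability $\iota$ and is independent of $w(u)$. By (G2) and Lemma~\ref{lem:exp},
\[-\iota^{-1}\E[1_H\Theta]\ge0.49\zeta-\E[\Pi f(z)1_{U\setminus G}(u)]\ge0.47\zeta-T^{-1/2}.\]
With~\eqref{eq:test} this yields $0.47\zeta\le T^{-1/2}+16T\e\sqrt q\le\beta/4$. So $\zeta\le\beta$, and the partition of $Z$ determines $L$ up to $\beta$, as required.

The induction at the end of Section~\ref{sec:LB} now runs for $\lfloor sq/2\rfloor$ rounds. Hence $\cP$ has order at least $\Ack_k(\lfloor sq/2\rfloor)$, and $sq=\Omega_k(\e^{-2}\log(1/p))$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:RS}}\label{sub:cor}

We recall the definitions of~\cite{RS}, in the weak form used in~\cite{MS}. A set $F$ is \emph{$(\e,d)$-regular} in a polyad $P$ if $d_F(P\cap S)=d\pm\e$ for every cylinder $S$ with $|P\cap S|\ge\e|P|$. A partition of $H$ is \emph{$\e$-regular} if the polyads in which $H$ is not $(\e,d)$-regular for any $d$ cover at most $\e(kn)^k$ tuples. It is \emph{$f$-equitable} if it is split as in Definition~\ref{def:eq}, with each part of $\cP_I$ being $(f(1/a),1/a_{|I|})$-regular in its polyad.

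An $f$-equitable partition is $f(1/a)$-equitable in our sense. Conversely, by Lemma~\ref{lem:count}, a $\rho$-equitable partition is $f$-equitable once $\rho\le2^{-k-2}f(1/a)^2a^{-2^k}$. A regular polyad $P$ contributes at most $2\e|P|$ to the irregularity, and any polyad contributes at most $|P|$. So an $\e$-regular partition has irregularity at most $(k^k+2)\e n^k$. The corollary follows from the construction above with $p=1/2$, $D=2^k$ and $2(k^k+2)\e$ in place of $\e$. \qed

\section{Matching Upper Bounds}\label{sec:UB}

In this section $C$ denotes constants depending only on $\ell$ and $D$, and $n$ is large in terms of all other parameters. We write $\Ack_j^{(t)}$ for the $t$-fold iterate of $\Ack_j$.

For a colouring $c$ of a set and a subset $R$, let $\pi_R$ be the distribution of $c$ on $R$. Let $\Ent(c\mid\cQ)$ be the entropy, in nats, of the colour of a random point given its part in $\cQ$. If $\cR$ refines $\cQ$, then $\Ent(c\mid\cQ)-\Ent(c\mid\cR)$ is the mean of the divergence $\KL(\pi_R\|\pi_P)$, where $R\in\cR$ and $P\in\cQ$ contain a random point. We use three standard inequalities.
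\begin{itemize}
\item Pinsker's inequality: $\|\pi-\pi'\|_1^2\le2\KL(\pi\|\pi')$.
\item Fano's inequality: if $\cQ$ determines a colouring $c$ with at most $N$ colours up to $1/N$, then $\Ent(c\mid\cQ)\le(1+2\ln N)/N$.
\item For distributions on $\{0,1\}$ with means $x,y$,
\begin{equation}\label{eq:KL}
\KL(x\|y)=\int_y^x\frac{x-t}{t(1-t)}\,dt\ge\frac{(x-y)^2}{2\max\{x,y\}}.
\end{equation}
\end{itemize}

\subsection{The entropy iteration}

We prove the next two lemmas together, by induction on $j$. In both of them $D\ge1$, $N\ge2$, and we are given colourings $c_I\colon V_I\to[N]$ for all $1\le|I|\le j$.

\begin{lemma}[Equitable refinement]\label{lem:refine}
Let $1\le j<k$. For some $M$ with $N\le M\le\Ack_j^{(C)}(N)$ there is an $M^{-D}$-equitable $j$-partition $\cP$, with parameters at most $M$, such that each $\cP_I$ determines $c_I$ up to $1/N$.
\end{lemma}

\begin{lemma}[Iteration]\label{lem:iter}
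Let $2\le j\le k$, $\tau\ge1/N$ and $\eta=\sum_{|I|=j}\Ent(c_I)$. For some $M$ with
\[N\le M\le\Ack_j\big(C(\eta/\tau+\log N)\big)\]
there is an $M^{-D}$-equitable $(j-1)$-partition $\cP$, with parameters at most $M$, and for each $|I|=j$ a refinement $\cR_I$ of $\partial_I\cP$, such that:
\begin{enumerate}
\item[(i)] $\cP_I$ determines $c_I$ up to $1/N$ whenever $|I|<j$;
\item[(ii)] $\sum_{|I|=j}\big(\Ent(c_I\mid\partial_I\cP)-\Ent(c_I\mid\cR_I)\big)\le\tau$;
\item[(iii)] for $|I|=j$ and every cylinder $S\subseteq V_I$,
\[\sum_{R\in\cR_I}\sum_{v\in[N]}\big|\,|R\cap S\cap c_I^{-1}(v)|-\pi_R(v)|R\cap S|\,\big|\le M^{-D}n^j.\]
\end{enumerate}
\end{lemma}

Property (iii) lets us change the distribution of colours on each $R$ as we wish.

\begin{claim}\label{cl:recolour}
Suppose (iii) holds. For each $R\in\cR_I$ fix a coupling of $\pi_R$ with a distribution $\pi'_R$ on a set of at most $M$ new colours. Recolour each $x\in R$ independently according to this coupling, conditioned on $c_I(x)$. Then with probability $1-o(1)$, every cylinder $S$ contains
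\[\sum_R\pi'_R(v)|R\cap S|\pm2M^{-D}n^j\]
points of each new colour $v$.
\end{claim}
\begin{proof}
By (iii), the expected number is within $M^{-D}n^j$ of the sum. A further deviation of $M^{-D}n^j$ has probability at most $2\exp(-2M^{-2D}n^j)$. There are at most $2^{jn^{j-1}}$ cylinders.
\end{proof}

\begin{proof}[Proof of Lemmas~\ref{lem:refine} and~\ref{lem:iter}]
\emph{Lemma~\ref{lem:refine} for $j=1$.} Sort each $V_i$ by colour and cut it into $M=2N^2$ intervals of nearly equal length. Fewer than $N$ intervals contain two colours.

\emph{Lemma~\ref{lem:iter} for $j$, given Lemma~\ref{lem:refine} for $j-1$.}
For a family $\cQ$ of partitions $\cQ_J$ of $V_J$, $|J|=j-1$, let $\partial_I\cQ$ classify the tuples of $V_I$ by the parts containing their $(j-1)$-element restrictions. Put
\[\Phi(\cQ)=\sum_{|I|=j}\Ent(c_I\mid\partial_I\cQ)\in[0,\eta].\]
Lemma~\ref{lem:refine} gives an initial pair $\cP,M$ satisfying (i).

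Given $\cP$ and $M$, start with $\cQ_J=\cP_J$. Suppose that some cylinder in some $V_I$ is defined by sets $S_i$ such that splitting each $\cQ_{I\setminus\{i\}}$ by $S_i$ lowers $\Phi$ by more than $M^{-2D}/2$. Then make this split, and repeat. Since $\eta\le2^\ell\ln M$, the process stops after at most $M^C$ steps, each of which at most doubles the number of parts of any $\cQ_J$. Put $\cR_I=\partial_I\cQ$.

For any cylinder $S\subseteq V_I$, the corresponding split would divide the parts $R\in\cR_I$ into pieces $R'$, each contained in $S$ or disjoint from it. Pinsker's inequality and the stopping rule give $\sum_{R'}|R'|\,\|\pi_{R'}-\pi_R\|_1\le M^{-D}n^j$. This implies (iii).

If $\Phi(\cP)-\Phi(\cQ)\le\tau$, we are done. Otherwise apply Lemma~\ref{lem:refine} with $N'=2^{M^C}$, for a large enough $C$, to the colourings $c_J$, $|J|<j$. When $|J|=j-1$, we let the colour record the part of $\cQ_J$ as well. The resulting $\cP'$ satisfies (i), and by Fano's inequality
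\[\Phi(\cP')\le\Phi(\cQ)+\ell2^\ell(1+2\ln N')/N'\le\Phi(\cP)-\tau/2.\]
We continue with $\cP'$. This can happen at most $2\eta/\tau$ times, and each time $M$ is replaced by a number that is at most $\Ack_{j-1}^{(C)}(M)$. The bound on $M$ follows, since $N\le\Ack_j(\lceil\log N\rceil)$ and $\Ack_{j-1}^{(t)}(\Ack_j(x))=\Ack_j(x+t)$.

\emph{Lemma~\ref{lem:refine} for $j$, given Lemma~\ref{lem:iter} for $j$.}
Put $a_j=4N^2$ and $\tau=1/(16N^2)$. Apply Lemma~\ref{lem:iter} with $16N^2$ in place of $N$ and $D'=D+2\ell+1$ in place of $D$. Then $a_j\le M\le\Ack_j(N^C)$, which is a bound of the required form.

Fix $I$ with $|I|=j$. For each polyad $P\subseteq V_I$ choose $\kappa_P\colon[a_j]\to[N]$ that maps the uniform distribution to within total variation distance $N/a_j=1/(4N)$ of $\pi_P$. By (ii) and Pinsker's inequality, the mean total variation distance between $\pi_R$ and $\pi_P$, for $R\subseteq P$, is at most $1/(4N)$. So we can couple each $\pi_R$ with a uniform $v\in[a_j]$ in such a way that $\kappa_P(v)$ differs from the old colour with mean probability at most $1/(2N)$.

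By Markov's inequality and Claim~\ref{cl:recolour}, some recolouring satisfies the conclusion of the claim and has this discrepancy on at most a $1/N$-fraction of $V_I$. Split each polyad by the new colour to obtain $\cP_I$. This partition determines $c_I$ up to $1/N$. The claim, applied to the cylinders $P\cap S$, gives equitability. Indeed, every box has at least $(n/2M)^j$ points, and $2M^{-D'}n^j\le M^{-D}(n/2M)^j$.
\end{proof}

\subsection{The upper bounds in Theorems~\ref{thm:delta} and~\ref{thm:irr}}

Let $H$ have density $p'\ge p$. We apply Lemma~\ref{lem:iter} with $j=\ell=k$, with $c_{[k]}$ the indicator of $H$, and with all other colourings constant. Then $\eta\le p'\ln(e/p')$. Below, $P$ is a polyad on $[k]$ and $R\in\cR_{[k]}$ is contained in $P$. We abbreviate $d_P=d_H(P)$ and $d_R=d_H(R)$. There are at most $M^{2^k}$ polyads, and $\cP$ has order at most $kM$.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:irr}]
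Take $\tau=\e^2p'/16$, $N=\lceil16/(\e^2p)\rceil$, and $2D$ in place of $D$. Then $M\le\Ack_k(C\e^{-2}\log(1/p))$ and $M^{-2D}\le(\e/a)^D$. By (ii), \eqref{eq:KL} and Cauchy--Schwarz, the mean of $|d_R-d_P|$ is at most $\sqrt{4p'\tau}=\e p'/2$. Using (iii) once for each polyad,
\[\irr(H,\cP)\le\big(\e p'/2+M^{2^k-2D}\big)n^k\le\e|H|.\qedhere\]
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:delta}]
Take $\tau=\delta p'/48$ and $N=\lceil48/(\delta p)\rceil$, and let $D$ be large in terms of $k$. Then $M\le\Ack_k(C\delta^{-1}\log(1/p))$. Lemma~\ref{lem:count} applies with $\gamma=\delta^2/100$, so $\cP$ is $\ang\delta$-good.

Call $P$ \emph{light} if $d_P<\delta p'/4$. Define a new density $d'_R$ as follows. If $P$ is light, put $d'_R=0$. Otherwise put $d'_R=d_R$ if $|d_R-d_P|\le d_P/5$, and $d'_R=d_P$ if not. In the last case $|d_R-d_P|\ge\max\{d_R,d_P\}/6$, so $|d_R-d_P|\le12\KL(d_R\|d_P)$ by~\eqref{eq:KL}. Hence the mean of $|d_R-d'_R|$ is at most $\delta p'/4+12\tau=\delta p'/2$.

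Use Claim~\ref{cl:recolour} with optimal couplings, together with Markov's inequality. We obtain $H'$ with $|H\triangle H'|\le\delta|H|$ that is empty on light polyads and satisfies
\[|H'\cap P\cap S|=(1\pm\tfrac15)\,d_P|P\cap S|\pm\gamma d_P|P|\]
for all other $P$ and all cylinders $S$. Here we used $2M^{-D}n^k\le\gamma d_P|P|$. This holds for large $D$, because $d_P\ge1/M$, $\gamma\ge M^{-2}$ and, by Lemma~\ref{lem:count}, $|P|\ge\frac12M^{-2^k}(n/2M)^k$.

Now fix $i\in[k]$ and $(A,B)\in\cP_{[k]\setminus\{i\}}\times\cP_{\{i\}}$. Let $A'\subseteq A$ and $B'\subseteq B$ satisfy $\kappa=|A'||B'|/(|A||B|)\ge\delta^2$. By~\eqref{eq:unif}, each polyad $P\subseteq A\times B$ that is not light has
\[|H'\cap P\cap(A'\times B')|\ge\big(\tfrac45(\kappa-\gamma)-\gamma\big)d_P|P|\ge0.78\,\kappa\,d_P|P|,\qquad|H'\cap P|\le1.21\,d_P|P|.\]
Summing over $P$ shows that $H'$ is $\ang\delta$-regular on $(A,B)$.
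\end{proof}

\section{The Removal Lemma}\label{sec:removal}

\begin{proof}[Proof of Theorem~\ref{thm:removal}]
Let $F$ have vertex set $[\ell]$ and $f\ge1$ edges. Suppose that $H$ cannot be made $F$-free by deleting $\e n^k$ edges. A maximal family of edge-disjoint copies of $F$ then has $pn^k$ members, with $\e/f\le p\le1$. Let $V_1,\dots,V_\ell$ be copies of $V(H)$, and regard each member of the family as a point of $V_{[\ell]}$. For an edge $I$ of $F$, let $H_I\subseteq V_I$ consist of the restrictions of these points to $I$. By edge-disjointness, $|H_I|=pn^k$.

Apply Lemma~\ref{lem:iter} with $j=k$, $\tau=p/(64f)$, $N=\lceil64f^2/\e\rceil$ and $D$ large in terms of $F$. Take $c_I$ to be the indicator of $H_I$ for $I\in E(F)$, and constant otherwise. Since $\eta\le fp\ln(e/p)$, we get $M\le\Ack_k(O(\log(1/\e)))$.

For $I\in E(F)$, write $d_P,d_R$ for the densities of $H_I$ on a polyad $P\subseteq V_I$ and on a part $R\subseteq P$ of $\cR_I$. Call $R$ \emph{thin} if $d_R<d_P/2$; then $\KL(d_R\|d_P)\ge d_P/8$ by~\eqref{eq:KL}. Call $P$ \emph{bad} if $d_P<p/(4f)$, or if thin parts cover more than a $1/(4f)$-fraction of $P$. Summed over all $I$, bad polyads of the first kind contain at most $pn^k/4$ elements of the sets $H_I$. By (ii), those of the second kind contain at most $32f\tau n^k=pn^k/2$. So some member $x^*$ of the family has no edge in a bad polyad.

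Apply Lemma~\ref{lem:count} to $x^*$, with $E=[\ell]$, $\gamma=1/(4f)$, and $\mathcal J$ the family of all nonempty sets of size less than $k$. For each $I\in E(F)$, at most a $1/(2f)$-fraction of the points $x\in K$ have $x_I$ in a thin part. Writing $R(x_I)$ for the part of $\cR_I$ containing $x_I$, we obtain
\[\sum_{x\in K}\ \prod_{I\in E(F)}d_{R(x_I)}\ge\frac{|K|}2\Big(\frac p{8f}\Big)^f\ge M^{-D_1}n^\ell,\]
where $D_1$ depends only on $F$.

Replace the factors $d_{R(x_I)}$ by $1_{H_I}(x_I)$ one at a time. With the coordinates outside $I$ fixed, $1_K$ times the other factors is a product of $[0,1]$-valued functions, each omitting a coordinate of $I$. It is thus a convex combination of indicators of cylinders. By (iii), each replacement changes the sum by at most $M^{-D}n^\ell$.

For large $D$ this leaves at least $\frac12M^{-D_1}n^\ell$ homomorphisms from $F$ to $H$, of which only $O(n^{\ell-1})$ are not injective. So $H$ contains at least $n^\ell/\Ack_k(C\log(1/\e))$ copies of $F$, for a suitable $C=C(F)$.
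\end{proof}

\end{document}
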